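\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Span}[1]{\langle #1 \rangle}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[A geometric rule for maximal isotropic Grassmannians]
{A geometric Littlewood--Richardson rule for maximal isotropic Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize every product of Schubert classes on a maximal odd orthogonal or
Lagrangian Grassmannian by an explicit sequence of degenerations, carried out
in a larger Grassmannian of the same kind. In the orthogonal case these are
multiplicity-free in every characteristic. Over any large field, they turn
the Pieri-type formula, and every other product formula, into an isomorphism
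of finite schemes. Each factor of 2 by which a symplectic structure constant
exceeds the orthogonal one appears as the square root of a freely chosen
parameter. We also determine the non-reduced intersections that occur in
characteristic 2.
\end{abstract}

\maketitle

\section*{Introduction}

We give a geometric account of all products of Schubert classes on the
Grassmannians $B_n$ and $C_n$ of maximal isotropic subspaces of an odd
orthogonal or symplectic space. Sottile~\cite{So} treated products with a
special class. He derived the formulas of Hiller and Boe~\cite{HB} by finding
the points of a complex triple intersection, traced their powers of 2 to a
system of quadrics, and left characteristic 2 unexamined.

Here there may be any number of factors, and none need be special.
Theorem~\ref{thm:rule} breaks an intersection of Schubert varieties into
Schubert varieties by taking limits under root subgroups.
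Theorem~\ref{thm:scheme} then describes suitable zero-dimensional
intersections as schemes over the ground field. It explains the known
relation between the structure constants of $B_n$ and $C_n$: each orthogonal
solution corresponds to a cluster of symplectic solutions defined by
independent square roots. In characteristic 2 these clusters become
non-reduced points (Corollary~\ref{cor:problems}).

The structure constants themselves are given by Stembridge's
rule~\cite{St,Pr}. The Pieri-type formulas have been extended to flag
manifolds~\cite{BS}, quantum cohomology~\cite{BKT},
$K$-theory~\cite{BR,BCP}, and equivariant cohomology~\cite{LR,Tr}. Those
results are identities among classes. Our model is instead Vakil's geometric
rule for the classical Grassmannian~\cite{V1}, and his use of it to study
fields of definition~\cite{V2}. The method of lifting solutions through
multiplicity-free degenerations goes back to Sottile~\cite{So2}, who showed
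that problems made of Schubert divisors can have only real solutions on $B_n$
and none on $C_n$. Purbhoo~\cite{Pu} proved reality for all problems on $B_n$.

The combinatorics of our degenerations is that of the transition formulas of
Hamaker, Marberg, and Pawlowski~\cite{HMP1,HMP2}. Pawlowski~\cite{Pa}
identified their symmetric functions with classes of subvarieties of isotropic
Grassmannians, and noted that the transitions give Littlewood--Richardson
rules. So we claim no novelty for the numerical recursion. Transitions are
realized by Gr\"obner degenerations of matrix varieties in~\cite{KY,MP}, and
Knutson~\cite{Kn} recast Vakil's rule in terms of root subgroups. What we add
is the projective degeneration in both cases, its local structure, and the
control of its double components.

Section 1 states the results. Section 2 studies the varieties that occur, and
Section 3 computes their limits. In Section 4 we follow the points of a finite
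intersection back through the limits.

\section{The rule and the powers of 2}

Let $k$ be a field and write $\ov{\imath}$ for $-i$. In the {\em symplectic
case}, $V$ has basis $e_{\pm1},\ldots,e_{\pm n}$ and the form
$\sum_{i>0} x_i\wedge x_{\ov{\imath}}$. In the {\em orthogonal case}, $V$ has
one more basis vector $e_0$ and the quadratic form
$\sum_{i>0} x_ix_{\ov{\imath}}-x_0^2$. {\em In the symplectic case we assume
that $\operatorname{char}k\neq2$, except in
Corollary~\ref{cor:problems}\,(3).} Let $X(n)$ be the variety of isotropic
$n$-planes, which is $C_n$ or $B_n$ respectively.

A {\em flag} $F$ is a chain $F_1\subset\cdots\subset F_n$ of isotropic
subspaces with $\dim F_i=i$. A strict partition
$\lambda:n\geq\lambda_1>\cdots>\lambda_{\ell(\lambda)}>0$ gives the Schubert
variety
$$
X_\lambda F\ =\ \{H\in X(n)\mid \dim H\cap F_{n+1-\lambda_j}\geq j
\mbox{ for }1\leq j\leq\ell(\lambda)\}
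$$
of codimension $|\lambda|$. Its class is $P_\lambda$ on $B_n$ and $Q_\lambda$
on $C_n$.

Fix strict partitions $\lambda^1,\ldots,\lambda^s$, not all empty, and set
$$
d:=\sum|\lambda^i|,\qquad e(\nu):=\sum\ell(\lambda^i)-\ell(\nu),
\qquad N:=2d+2sn.
$$
The degenerations take place in $X:=X(N)$, on which $G=Sp_{2N}$ or
$SO_{2N+1}$ acts. Put $E_i=\Span{e_1,\ldots,e_i}$, $E=E_N$, and
$\ov{E}=\Span{e_{\ov1},\ldots,e_{\ov N}}$. Let $\Phi^c$ be the flag spanned by
the initial segments of
$$
e_1,\ldots,e_c,\ e_{\ov N},e_{\ov{N-1}},\ldots,e_{\ov{c+1}}.
$$

A point $H\in X$ with $H\cap\ov E=0$ is the graph of a linear map
$Z:E\to\ov E$, or in the orthogonal case of a map $w\mapsto v(w)e_0+Zw$. Write
$Z(w,w')=w^TZw'$. Isotropy says that $Z$ is symmetric, respectively that
$Z(w,w)=v(w)^2$ identically. We denote the point by $Z$, with $v$ understood.
Let $r_{ij}(Z)$ be the rank of the upper left $i\times j$ submatrix. For an
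involution $x$ of $\{1,\ldots,N\}$, put
$r_{ij}(x)=\#\{a\leq i\mid x(a)\leq j\}$ and
$$
O_x\ :=\ \{Z\mid r_{ij}(Z)=r_{ij}(x)\mbox{ for all }i,j\},
$$
with its reduced structure. A {\em position} is a pair $(p,q)$ with
$N\geq p\geq q\geq1$. The {\em diagram} $D(x)$ is the set of positions with
$q<x(p)$ and $p<x(q)$. It determines $x$.

For $j\neq0$, define $u_j(t)\in G$ by
$e_{\ov\jmath}\mapsto e_{\ov\jmath}+te_j$ in the symplectic case and by
$$
e_{\ov\jmath}\mapsto e_{\ov\jmath}+te_0+t^2e_j,\qquad e_0\mapsto e_0+2te_j
$$
in the orthogonal case. Basis vectors not mentioned are fixed. Set
$u_{pp}=u_{\ov p}$. For $p>q$, let $u_{pq}(t)$ send $e_q\mapsto e_q+te_{\ov p}$
and $e_p\mapsto e_p\pm te_{\ov q}$, with the sign $+$ in the symplectic case.

The Bruhat order has $y\leq z$ if $r_{ij}(y)\geq r_{ij}(z)$ for all $i,j$. Let
$\kappa(x)$ count the 2-cycles of $x$. Incitti~\cite{In} proved that this
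order on involutions is graded by $(\operatorname{inv}(x)+\kappa(x))/2$, which
equals $|D(x)|$. He also proved that if $z$ covers $y$, then $z$ is obtained
by changing two cycles of $y$ in one of the following ways:
$$
\begin{array}{cll}
\mbox{(M1)}&(a)(p)\ \to\ (a\,p)&a<p\\
\mbox{(M2)}&(a)(q\,p)\ \to\ (a\,p)(q)&a<q<p\\
\mbox{(M3)}&(a\,b)(q\,p)\ \to\ (a\,p)(q\,b)&a<q<b<p\\
\mbox{(M4)}&(a\,b)(q\,p)\ \to\ (a\,q)(b\,p)&a<b<q<p\\
\mbox{(M5)}&(a\,b)(p)\ \to\ (a\,p)(b)&a<b<p\\
\mbox{(M6)}&(a\,b)(q\,p)\ \to\ (a\,p)(b)(q)\quad&a<b<q<p.
\end{array}
$$
Set $b=a$ in (M1) and (M2), and $q=p$ in (M1) and (M5). We call $\{q,p\}$ the
{\em second cycle} of the move, and we call (M5) and (M6) {\em doubling} moves.

We now build a tree whose vertices carry involutions. Let $z(\lambda,c)$ be
the product of the transpositions $(c+1-j,\ c+\lambda_j)$ for
$1\leq j\leq\ell(\lambda)$. The root carries
$$
x_0\ :=\ z(\lambda^1,c_1)\cdots z(\lambda^s,c_s),\qquad c_i:=d+(2i-1)n.
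$$
There is one step for each position $(p,q)$ with $q>d$, taken in decreasing
lexicographic order, and each step adds a level to the tree. At step $(p,q)$,
the children of a vertex $x$ are as follows.
\begin{itemize}
\item If $(p,q)\notin D(x)$, the only child is $x$.
\item If $(p,q)\in D(x)$, let $y$ be the involution with
$D(y)=D(x)\setminus\{(p,q)\}$. (We will see that it exists.) The children are
the covers of $y$ given by moves with second cycle $\{q,p\}$.
\end{itemize}

\begin{thm}[Geometric rule]\label{thm:rule}
\
\begin{enumerate}
\item The intersection $\bigcap_i X_{\lambda^i}\Phi^{c_i}$ is supported on
$\ov{O_{x_0}}$ and is reduced along $O_{x_0}$.
\item At step $(p,q)$, each vertex $x$ satisfies the equality of cycles
$$
\lim_{t\to\infty}u_{pq}(t)\,\ov{O_x}\ =\
\sum_{z\ \mathrm{child\ of}\ x}m_z\,\ov{O_z}.
$$
Here $m_z=2$ for a doubling move in the symplectic case, and $m_z=1$ otherwise.
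\item For each leaf $z$ there is a $\nu$ with $z=z(\nu,d)$ and
$\ov{O_z}=X_\nu\Phi^d$. The path from the root to this leaf has $e(\nu)$
doubling moves.
\end{enumerate}
Consequently, if $g^\nu$ counts the leaves of shape $\nu$, then on $X(n)$
$$
P_{\lambda^1}\cdots P_{\lambda^s}=\sum_{\nu_1\leq n} g^\nu P_\nu
\qquad\mbox{and}\qquad
Q_{\lambda^1}\cdots Q_{\lambda^s}=\sum_{\nu_1\leq n} 2^{e(\nu)}g^\nu Q_\nu.
$$
\end{thm}

\begin{ex}
Let $\lambda^1=\lambda^2=(2)$. The second transposition of $x_0$ slides to the
left until, after a shift of indices, we reach $(1\,3)(4\,6)$. At step $(5,4)$
we have $y=(1\,3)(4\,5)$. The moves (M2), (M4), and (M6) give $(1\,3)(2\,5)$,
$(1\,4)(3\,5)$, and $(1\,5)$. These lead to leaves of shapes $31$, $31$, and
$4$. Thus $P_2^2=2P_{31}+P_4$ and $Q_2^2=2Q_{31}+2Q_4$.
\end{ex}

A field is {\em large} if every curve over it with a smooth rational point has
infinitely many rational points. Algebraically closed fields, $\mathbb R$,
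$\mathbb Q_p$, and all fields of Laurent series are large.

For a path $\pi$ from the root to a leaf, let $\nu(\pi)$ be the shape of the
leaf. In Section 4 we attach an integer to each doubling move of $\pi$ by a
combinatorial rule. These integers form a set $J(\pi)$ with $e(\nu(\pi))$
elements.

\begin{thm}\label{thm:scheme}
Let $k$ be large and let $S\subset X(n)$ be a closed subvariety of pure
dimension $d$. Suppose $F$ is a flag over $k$ such that, whenever $|\nu|=d$,
the scheme $S_\nu:=S\cap X_\nu F$ is \'etale over $k$ and lies in the open
Schubert cell. Put $S_\nu=\emptyset$ if $\nu_1>n$.
\begin{enumerate}
\item In the orthogonal case, there are flags $F^1,\ldots,F^s$ over $k$ with
$$
S\cap\bigcap_i X_{\lambda^i}F^i\ \simeq\ \coprod_\pi S_{\nu(\pi)}.
$$
\item In the symplectic case, choose any elements $\alpha_j\in k^\times$.
There are flags $F^1,\ldots,F^s$ over $k$ with
$$
S\cap\bigcap_i X_{\lambda^i}F^i\ \simeq\
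\coprod_\pi\Big( S_{\nu(\pi)}\times
\prod_{j\in J(\pi)}\Spec k[\theta]/(\theta^2-\alpha_j)\Big).
$$
\end{enumerate}
These are isomorphisms of $k$-schemes, and the intersections lie in the open
cells of the $X_{\lambda^i}F^i$.
\end{thm}

For example, take a partition $\mu$ and a single row, and let every $\alpha_j$
equal $\alpha$. Write $X_K$ for the special Schubert variety and
$T=\Spec k[\theta]/(\theta^2-\alpha)$. As in~\cite{So}, let $\delta$ count the
components of a skew row $\nu/\mu$, and let $\varepsilon$ count those which
miss the first column. The two Pieri-type formulas become
$$
S\cap X_\mu\cap X_K\simeq\coprod_\nu 2^{\delta-1}S_\nu
\quad\mbox{and}\quad
S\cap X_\mu\cap X_K\simeq
\coprod_\nu 2^{\delta-1}\big(S_\nu\times T^{\varepsilon-\delta+1}\big),
$$
where $\nu/\mu$ runs over skew rows and a coefficient counts disjoint copies.

The case $S=X(n)$ concerns Schubert problems.

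\begin{cor}\label{cor:problems}
Let $k$ be algebraically closed and $d=\binom{n+1}{2}$. Suppose that
$g:=\deg P_{\lambda^1}\cdots P_{\lambda^s}$ is positive, and put
$e=\sum\ell(\lambda^i)-n$. Consider $\bigcap_iX_{\lambda^i}F^i$ for general
flags.
\begin{enumerate}
\item On $B_n$ it consists of $g$ reduced points, even in characteristic $2$.
\item On $C_n$ with $\operatorname{char}k\neq2$ it consists of $2^eg$ reduced
points. Its monodromy group contains an elementary abelian $2$-group with
exactly $g$ orbits, each of size $2^e$.
\item On $C_n$ with $\operatorname{char}k=2$ it is a disjoint union of $g$
copies of
$$
\Spec k[\theta_1,\ldots,\theta_e]/(\theta_1^2,\ldots,\theta_e^2).
$$
\end{enumerate}
\end{cor}

Here is the plan of the proofs. The translates $u_{pq}(t)\ov{O_x}$ are the
fibres of a rational function on $\ov{O_y}$. We find its poles by reducing to
matrices of size at most 4. A point lifts uniquely from a simple component of
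the limit, while lifting from a double component requires a square root. The
key to Theorem~\ref{thm:scheme} is that this square root always compares the
parameters of two {\em consecutive} diagonal steps.

\section{The varieties indexed by involutions}

All varieties in Sections 2 and 3 are defined over the prime field, so
reducedness and normalization are unaffected by field extension.

In both cases, $Z(w,w)=0$ implies $Z(w,\cdot)=\pm Z(\cdot,w)$. Hence for
$j\leq i$,
\begin{equation}\label{eq:kernel}
\{w\in E_j\mid Z(E_i,w)=0\}\ =\ \{w\in E_j\mid Z(w,E_i)=0\},
\end{equation}
and $v$ vanishes on this space. It follows that $r_{ij}(Z)=r_{ji}(Z)$. So the
$O_x$ partition the open set $X^\circ$ of invertible $Z$, which consists of
the $H$ with $H\cap E=H\cap\ov E=0$. It also follows that for $H\in O_x$,
\begin{equation}\label{eq:dim}
\dim H\cap\Phi^c_{N-i}\ =\ c-r_{c+i,c}(x)\ =\ \#\{a\leq c\mid x(a)>c+i\}.
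\end{equation}

Call a position $(p,q)$ {\em active} for $Z$ if
$r_{p-1,q}=r_{p,q-1}=r_{p-1,q-1}$. Then some $w\in e_q+E_{q-1}$ has
$Z(E_{p-1},w)=0$. Define
$$
f_{pq}(Z)\ :=\ Z(e_p,w),
$$
except that $f_{pp}(Z):=v(w)$ in the orthogonal case, where
$Z(e_p,w)=v(w)^2$. The value is independent of $w$. It is a regular function
on any variety where the position is active and $r_{p-1,q-1}$ is constant.

At an active position, $r_{pq}=r_{p-1,q-1}$ if $f_{pq}=0$, and $r_{pq}$ is one
larger otherwise. At any other position,
$r_{pq}=r_{p-1,q}+r_{p,q-1}-r_{p-1,q-1}$. On $O_x$ the active positions are
those of $D(x)$, where $f_{pq}=0$, and those with $x(p)=q$. For the latter we
call $f_{pq}$ the {\em pivot} of the cycle $\{q,p\}$. Downward row operations
and rightward column operations reduce $Z$ to a monomial matrix whose entries
are the numbers $\pm Z(e_p,w)$. Therefore
\begin{equation}\label{eq:det}
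\det Z\ =\ \pm\prod_{x(p)=q<p}f_{pq}^2\ \prod_{x(p)=p}f_{pp}^{\,\iota},
\end{equation}
where $\iota=1$ in the symplectic case and $\iota=2$ in the orthogonal case.

\begin{lemma}\label{lem:strata}
\
\begin{enumerate}
\item The element $u_{pq}(t)$ adds $t$ to $f_{pq}$ and preserves $f_{ij}$ at
lexicographically earlier positions. It preserves the rank at a position
$(i,j)$ unless $i\geq p$ and $j\geq q$.
\item $O_x$ is smooth and geometrically irreducible, of codimension $|D(x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orthogonal $u_{pp}(t)$ adds $t$ to $v(e_p)$ and changes only row $p$ of
$Z$. For $w\in E_{p-1}$ it adds $2tv(w)$ to $Z(e_p,w)$. Every other
$u_{pq}(t)$ adds $t$ to $Z_{pq}$ and changes nothing else except $Z_{qp}$.
Statement (1) follows from this, the symmetry of ranks, and the vanishing of
$v$ on~\eqref{eq:kernel}.

Apply the $u_{pq}(t_{pq})$ to the point $E$ in increasing lexicographic order.
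The result has $Z_{qp}=\pm t_{pq}$ for $q<p$, and $Z_{pp}$ (respectively
$v(e_p)$) equals $t_{pp}$. So the $t_{pq}$ are coordinates on the affine space
of all $Z$. By (1), $f_{pq}$ is $t_{pq}$ plus a function of earlier
coordinates. Impose the rank conditions in this order. Each position of $D(x)$
determines one coordinate, each cycle excludes one value of a coordinate, and
the other positions impose nothing.
\end{proof}

A set $I$ of positions is {\em upper} if it contains each position $(i,j)$
with $i\geq p$ and $j\geq q$ for some $(p,q)\in I$. Let $U_I$ be the connected
group generated by the $u_{pq}(t)$ with $(p,q)\in I$.

\begin{lemma}\label{lem:sweep}
If $I$ is upper, a general point of $U_IO_x$ lies in $O_y$, where
$D(y)=D(x)\setminus I$. Hence $\ov{O_x}$ is $U_I$-stable if and only if
$D(x)\cap I=\emptyset$.
\end{lemma}

\begin{proof}
The set $U_IO_x$ is irreducible and meets $X^\circ$, so its general point lies
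in some $O_y$. A position $(i,j)$ belongs to a diagram exactly when
$r_{ij}=r_{i-1,j-1}$. Thus $D(x)$ and $D(y)$ agree outside $I$. No $(i,j)\in I$
lies in $D(y)$, because $u_{ij}(t)$ adds $t$ to $f_{ij}$. The last statement
follows.
\end{proof}

\begin{lemma}\label{lem:free}
If $z$ covers $y$, then $r_{c,y(c)}(y)=r_{c,y(c)}(z)$ for every $c$ not
involved in the move. In particular, $y$ has no cycle $\{a',b'\}$ with
$a'\leq b'$ and
\begin{equation}\label{eq:free}
a<a'<q,\qquad b<b'<p.
\end{equation}
For {\rm(M4)}, read $b'<q$ in place of $b'<p$.
\end{lemma}

\begin{proof}
On the indices that it involves, each move raises
$(\operatorname{inv}+\kappa)/2$ by 1. The number of inversions between these
indices and any other index $c$ rises by
$2(r_{c,y(c)}(y)-r_{c,y(c)}(z))\geq0$. Since $|D(z)|=|D(y)|+1$, all these terms
vanish. Finally, each move lowers $r_{a'b'}$ throughout the stated range.
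\end{proof}

Suppose $z$ covers $y$. The set $W:=O_y\cup O_z$ is locally closed, by
semicontinuity of rank. Give it the reduced structure. Let $\widetilde W$ be
its normalization and $\widetilde O\subset\widetilde W$ the reduced preimage of
$O_z$.

\begin{lemma}\label{lem:local}
\
\begin{enumerate}
\item $W$ is open in $\ov{O_y}$, $\widetilde W$ is smooth, and $\widetilde O$
is a smooth divisor. We have $\widetilde W=W$ except for the symplectic
{\rm(M6)}. There $\widetilde O\to O_z$ is \'etale, and its fibre over $\xi$ is
given by $\theta^2=-f_{bb}(\xi)f_{qq}(\xi)$.
\item The pivots of cycles not involved in the move are units on $W$. Along
$\widetilde O$ the pivot $f_{ba}$ vanishes and $f_{pq}$ has a pole. This pole
is double for the symplectic {\rm(M5)} and simple otherwise.
\item In the symplectic case, let $h$ be a local equation of $O_z$ at $\xi$.
Write $\sim$ for equality of non-zero values at $\xi$ up to squares. Then
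$$
\mbox{\rm(M1)}\ \ f_{aa}f_{pp}\sim-1,\qquad
\mbox{\rm(M2)}\ \ h^{-2}f_{aa}\sim f_{qq},\qquad
\mbox{\rm(M5)}\ \ h^2f_{pp}\sim f_{bb},
$$
with pivots of $y$ on the left and pivots of $z$ on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{i,j\}$, with $i\leq j$, be a cycle not involved in the move. By
Lemma~\ref{lem:free}, $r_{j-1,i-1}$ is constant on $W$. So the pivot of this
cycle is a unit on $W$. We show that the cycle may be deleted.

Let $\widehat W$ consist of a point $Z\in W$ together with vectors
$w_i\in e_i+E_{i-1}$ and $w_j\in e_j+E_{j-1}$ (one vector if $i=j$) such that
$$
Z(E_{j-1},w_i)\ =\ Z(E_{i-1},w_j)\ =\ 0.
$$
These linear systems are solvable and have constant rank. Hence
$\widehat W\to W$ is a Zariski locally trivial bundle of affine spaces. The
form $Z$ is non-degenerate on $\Pi=\Span{w_i,w_j}$. For $l\neq i,j$, let
$w_l\in e_l+\Pi$ be the vector with $Z(w_l,\Pi)=0$. Then $w_l=e_l$ for $l<i$,
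and $w_l\in e_l+\Span{w_i}$ for $i<l<j$. So the basis $w_1,\ldots,w_N$ is
unitriangular. Let $Z'$ be the restriction of $Z$ (and $v$) to the $w_l$ with
$l\neq i,j$.

In this basis, downward row and rightward column operations reduce $Z$ to the
direct sum of $Z'$ and a monomial matrix on $\Pi$. This is clear in the
symplectic case. In the orthogonal case, the only extra entries are the
$2v(w_j)v(w_l)$ in row $j$. By~\eqref{eq:kernel}, $v|_{E_{i-1}}$ is a
combination of the first $i-1$ rows restricted to $E_{i-1}$. These rows
therefore clear the entries with $l<i$. Column $i$, which is zero outside row
$j$, clears the rest.

Thus $Z'$ lies in $W'=O_{y'}\cup O_{z'}$, where $y'$ and $z'$ are obtained by
deleting $\{i,j\}$, and the remaining pivots are unchanged (up to sign, for
orthogonal fixed points). Conversely, we may choose independently a point
$Z'\in W'$, a basis of the above shape, and a non-degenerate form on $\Pi$,
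with $Z(w_i,w_i)=0$ if $i<j$. These determine a unique point of $\widehat W$.
So $\widehat W$ is the product of $W'$ with a smooth irreducible variety.
Normalization commutes with smooth base change, and points of $W$ lift to
$\widehat W$ with the same residue field. The lemma for $W'$ therefore implies
it for $W$.

We may now assume that the move involves every index. Let $\Delta_l$ be the
$l$th leading principal minor. In the orthogonal case $Z=A+vv^T$ with $A$
alternating, and
$$
\Delta_1=v_1^2,\qquad\Delta_2=A_{12}^2,\qquad
\Delta_3=(v_1A_{23}-v_2A_{13}+v_3A_{12})^2.
$$
In each case $W$ is open in the locus described below.

(M1) The locus is the whole space. Take $h=f_{11}$, which is $Z_{11}$ or
$v_1$. In the symplectic case $f_{11}f_{22}=\det Z$, which equals $-Z_{12}^2$
on $O_z$.

(M2) The locus is $\Delta_2=0$, and $Z_{22}\neq0$ on $O_z$. In the symplectic
case take $h=Z_{12}$, so that $f_{11}=Z_{11}=h^2/Z_{22}$. On $O_z$ we have
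$f_{22}=Z_{22}$. In the orthogonal case the locus is $A_{12}=0$, and
$h=v_1=f_{11}$.

(M3) The locus is the linear space on which the upper left $2\times2$ block
vanishes. Take $h=Z_{31}=f_{31}$.

(M5) The locus is $Z_{11}=0$ or $v_1=0$. Take $h=Z_{21}=f_{21}$. In the
symplectic case $h^2f_{33}=-\det Z$, which equals $Z_{13}^2f_{22}$ on $O_z$.

(M4) and (M6) The locus is $\Delta_1=\Delta_3=0$, that is,
$$
Z_{11}=0,\qquad Z_{22}Z_{13}^2-2Z_{23}Z_{12}Z_{13}+Z_{33}Z_{12}^2=0
$$
in the symplectic case, and $v_1=0$, $v_2A_{13}=v_3A_{12}$ in the orthogonal
case. Take $h=Z_{21}=f_{21}$. For (M4) we have $Z_{13}\neq0$ on $O_z$, and we
solve for $Z_{22}$ or $v_2$. For the orthogonal (M6) we have $v_2\neq0$ on
$O_z$, and we solve for $A_{13}$. For the symplectic (M6), both $Z_{22}$ and
$Z_{22}Z_{33}-Z_{23}^2=f_{22}f_{33}$ are non-zero on $O_z$. Near $O_z$ the
normalization is the smooth variety
$$
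Z_{11}=0,\qquad Z_{13}=\theta Z_{12},\qquad
Z_{22}\theta^2-2Z_{23}\theta+Z_{33}=0.
$$

In every case $h$ is a local coordinate defining $\widetilde O$, and we have
found the order of $f_{ba}$. Since $\det Z$ is a unit, \eqref{eq:det} gives
the order of $f_{pq}$.
\end{proof}

\section{Limits of intersections of Schubert varieties}

The first $d$ and last $d$ indices keep the limits from having components
outside $X^\circ$. Let
$$
\Lambda\ :=\ \Span{e_1,\ldots,e_d,\ e_{\ov N},\ldots,e_{\ov{N-d+1}}}.
$$
The stabilizer of $\Lambda$ in $G$ contains every $u_{pq}(t)$ with $q>d$. Let
$R$ be its connected normal subgroup generated by $GL(\Lambda)$ and the
unipotent radical. Then $R$ acts trivially on $\Lambda^\perp/\Lambda$, and it
contains $u_j(t)$ whenever $e_j\in\Lambda$.

\begin{lemma}\label{lem:boundary}
An irreducible $R$-stable closed subvariety $Y\subset X$ of codimension at
most $d$ meets $X^\circ$.
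\end{lemma}

\begin{proof}
Work over $\ov k$. Let $L$ be $E$ or $\ov E$, and let $H\in Y$ minimize
$\dim H\cap L$. There are $d$ indices $j$ with $e_j\in\Lambda$ and
$e_{\ov\jmath}\in L$. For one of them, let $L_0$ be spanned by the other basis
vectors of $L$. The spaces $u_j(t)L$ are distinct and contain $L_0$. If
$H\cap u_j(t)L\neq H\cap L_0$, then $u_j(t)L$ equals the isotropic space
$L_0+H\cap L_0^\perp$. This happens for at most one $t$. Since $u_j(-t)H\in Y$,
minimality forces $H\cap L\subset L_0$.

Thus $H\cap L$ lies in a fixed subspace of dimension $N-d$. To meet that
subspace is a special Schubert condition of codimension $d+1$. Hence
$H\cap L=0$ for general $H\in Y$.
\end{proof}

To return to $X(n)$, fix an isotropic $M$ of dimension $N-n$ and identify
$X(n)$ with $\{H\in X\mid H\supset M\}$. A flag $\Phi$ with
$\Phi_{N-n}\cap M^\perp=0$ {\em induces} a flag $F$ in $M^\perp/M$, where $F_j$
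is the image of $\Phi_{N-n+j}\cap M^\perp$. Every $F$ arises in this way, and
\begin{equation}\label{eq:restrict}
X(n)\cap X_\lambda\Phi\ =\ X_\lambda F
\end{equation}
as schemes, with the right side empty if $\lambda_1>n$. Indeed, on the open
set $H\cap\Phi_{N-n}=0$, passing to $\Phi_{N-n}^\perp/\Phi_{N-n}$ gives a
smooth retraction onto $X(n)$. The preimage of $X_\lambda F$ is the part of
$X_\lambda\Phi$ in this open set.

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
(1) Column $c+1-j$ of $D(z(\lambda,c))$ has $\lambda_j+2j-1-\ell(\lambda)$
elements, so the diagram has $|\lambda|$ elements. With~\eqref{eq:dim} this
gives
\begin{equation}\label{eq:schubert}
\ov{O_{z(\lambda,c)}}\ =\ X_\lambda\Phi^c.
\end{equation}
The factors of $x_0$ are supported on the disjoint intervals $(c_i-n,c_i+n]$.
So $O_{x_0}$ has codimension $d$ and lies in
$\bigcap X_{\lambda^i}\Phi^{c_i}$.

The subspaces defining these Schubert varieties all contain $\Lambda$. Each
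component of the intersection is therefore $R$-stable, and it has codimension
at most $d$. By Lemma~\ref{lem:boundary}, its general point lies in some $O_x$
with $|D(x)|\leq d$. By~\eqref{eq:dim}, the ranks of $x$ are at most those of
$x_0$ at all $(c_i+l,c_i)$ with $0\leq l<n$. These pairs and their transposes
include every lower right corner of the Rothe diagram
$\{(i,j)\mid j<x_0(i),\ i<x_0(j)\}$. The rank inequalities at those corners
imply all the others~\cite[Lemma 3.10]{Fu}. Hence $x\geq x_0$, and so $x=x_0$.

For reducedness, cut $\{1,\ldots,N\}$ into blocks at the points $c_i\pm n$.
Consider the neighborhood of $O_{x_0}$ in $X^\circ$ where $Z$ is
non-degenerate on $E_c$ at each cut $c$. Replace $e_l$ by the vector
$w_l\in e_l+E_c$ with $Z(w_l,E_c)=0$, where $c$ is the last cut before $l$.
This makes $Z$ block upper triangular. It identifies the neighborhood with the
product of an affine space and the spaces of diagonal blocks. The $i$th
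Schubert condition involves only the block containing $c_i$. So the
intersection is a product of reduced varieties there.

(2) Let $I$ be the set of positions whose steps precede a given level. It is
upper. We prove by induction that each vertex $x$ of that level has
$|D(x)|=d$, and that $\ov{O_x}$ is stable under $R$ and $U_I$. Let the next
step be $(p,q)$, and put $I'=I\cup\{(p,q)\}$, $u=u_{pq}$, and $f=f_{pq}$. If
$(p,q)\notin D(x)$, then $\ov{O_x}$ is $U_{I'}$-stable by
Lemma~\ref{lem:sweep}, and it is its own limit.

Suppose $(p,q)\in D(x)$. Lemma~\ref{lem:sweep}, applied to $I'$, produces $y$.
The ranks of $x$ and $y$ agree outside $I'$. So $(p,q)$ is active for $y$,
which makes $\{q,p\}$ a cycle of $y$. We also record that
\begin{equation}\label{eq:same}
\mbox{$x$ and $y$ have the same cycles inside $\{1,\ldots,p-1\}$.}
\end{equation}
The map $O_x\times\mathbb A^1\to\ov{O_y}$ given by $(Z,t)\mapsto u(t)Z$ is
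birational, since $f$ recovers $t$ and the dimensions agree. Let
$\Gamma\subset X\times\mathbb P^1$ be the closure of the graph of $f$ on $O_y$.
Its fibre over a finite $t$ is $u(t)\ov{O_x}$, and the limit is the fibre
$\Gamma_\infty$.

Each finite fibre is $R$-stable, because $u(t)$ normalizes $R$. The group
$U_{I'}$ preserves $\ov{O_y}$ and changes $f$ only by constants. Hence every
component of $\Gamma_\infty$ is stable under $R$ and $U_{I'}$.

Such a component has codimension $d$ and lies in $\ov{O_y}\setminus O_y$. By
Lemma~\ref{lem:boundary}, its general point lies in some $O_z$ with $z>y$.
Since $|D(y)|=d-1$, the component is $\ov{O_z}$ and $z$ covers $y$. The limit
cycle is the image of the polar divisor of $f$ on the normalization of
$\Gamma$. Lemma~\ref{lem:local} shows which covers occur and gives their
multiplicities.

(3) At a leaf, $\ov{O_z}$ is stable under $R$, the $u_{pq}(t)$ with $q>d$, and
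the upper triangular subgroup of $GL(E)$. The group that these generate
contains the Borel subgroup fixing $\Phi^d$. Hence $\ov{O_z}=X_\nu\Phi^d$ with
$|\nu|=d$, and $z=z(\nu,d)$ by~\eqref{eq:schubert}.

The number $\kappa$ counts the diagonal positions in a diagram. So
$\kappa(y)=\kappa(x)-1$ if $p=q$, and $\kappa(y)=\kappa(x)$ otherwise. From the
list of moves, a child has $\kappa(z)=\kappa(x)-1$ after a doubling move and
$\kappa(z)=\kappa(x)$ otherwise. A path therefore has
$\kappa(x_0)-\ell(\nu)=e(\nu)$ doubling moves.

The product formulas follow on $X$, and then on $X(n)$ by~\eqref{eq:restrict}.
\end{proof}

\section{Zero-dimensional intersections}

We first define $J(\pi)$. Given a vertex $x$, let $m$ be the largest integer
such that step $(m,m)$ is still to come, with $m=d$ at the leaves. An {\em arc}
of $x$ is an interval $[a,b]$ with $a<b=x(a)\leq m$. The {\em marks} of $x$ are
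its fixed points in $(d,m]$ together with $m+1$. Two consecutive marks $c<c'$
are {\em linked} if $[c,c']$ meets no arc.

\begin{lemma}\label{lem:arcs}
No arc of a vertex contains another, and every arc ends to the right of $d$.
If a child $z$ comes from a doubling move, then $b$ and $q$ are linked marks
of $z$.
\end{lemma}

\begin{proof}
The first statement holds at the root. By~\eqref{eq:same}, new arcs arise only
from (M3) and (M4), which replace $[a,b]$ by $[q,b]$ and $[a,q]$ respectively.
Both end to the right of $d$. By induction, another arc $[a',b']$ containing
$[q,b]$ has $a'>a$, and one contained in $[a,q]$ has $b'>b$. Either
contradicts Lemma~\ref{lem:free}.

After a doubling move, $b>d$ and $q$ are marks of $z$. By
Lemma~\ref{lem:free}, there is no mark between them. An arc $[a',b']$ of $z$
meeting $[b,q]$ has $a'<q$ and $b<b'<p$, so $a'<a$ by the same lemma. It would
then contain the arc $[a,b]$ of the parent.
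\end{proof}

Let $z$ be a child of $x$. Each mark $c$ of $x$ has a {\em successor} among
the marks of $z$, except for $c=m+1$ at a diagonal step. The successor is $q$
if $c=a$ in (M1) or (M2), and it is $c$ otherwise. Distinct marks have
distinct successors.

Given a path $\pi$ from a vertex to a leaf, we label the marks along it,
starting at the leaf. The mark $m+1$ has label $m+1$. Every other mark takes
the label of its successor. Write $\rho_\pi(c)$ for the label of $c$. At each
doubling move of $\pi$, record the label of the mark $q$ of the child, and let
$J(\pi)$ be the set of recorded labels.

Each label travels toward the root along a single chain of marks. That chain
ends when the label is recorded, since $q$ is then not a successor. So the
recorded labels are distinct.

\begin{lemma}\label{lem:labels}
Linked marks $c<c'$ satisfy $\rho_\pi(c')=\rho_\pi(c)+1$.
\end{lemma}

\begin{proof}
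We use induction from the leaf, which has only one mark. Let $c<c'$ be linked
marks of $x$, let the next step be $(p,q)$, and let $z$ be the child on $\pi$.
We use~\eqref{eq:same} and Lemma~\ref{lem:free} throughout.

Suppose first that $p=q$ and $c'=p+1$. We must show that $c$ has successor $p$.
If $z=x$, then $x(p)\leq p$. No arc ends at $p$, so $c=p$. For (M1), there is
no fixed point between $a$ and $p$, so $c=a$. For (M5), there is none between
$b$ and $p$, so $[c,c']$ meets $[a,b]$. This last case is thus impossible.

In all other cases we show that the successors of $c$ and $c'$ are linked.
This is clear if $z=x$, and also for (M3), which only shrinks an arc. For
(M4), (M5), and (M6), the interval $[c,c']$ misses $[a,b]$, and $x$ has no mark
in $(b,q]$. So $[c,c']$ misses $[a,q]$, which contains every new mark and arc.
For (M1) and (M2), the interval $(a,q]$ contains no mark of $x$ and no left end
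of an arc. If $c'=a$, then $[c,q]$ still meets no arc. If $c=a$, the interval
shrinks to $[q,c']$. Otherwise $[c,c']$ misses $[a,q]$.
\end{proof}

We need two properties of a large field $k$~\cite[Proposition 1.1]{Po}. A
$k$-variety with a $k((\tau))$-point has a $k$-point. A smooth irreducible
$k$-variety with a $k$-point has a dense set of them. Regard $S$ as a
subvariety of $X$.

\begin{lemma}\label{lem:large}
Let $k$ be large. Suppose we have finitely many closed subvarieties
$Y\subset X$ of pure codimension $d$. For each, fix a smooth open subset
$Y^\circ$, a finite \'etale $k$-scheme $T$, and, if
$\operatorname{char}k\neq2$, finitely many pairs $(f,\sigma)$ of units on
$Y^\circ$ and $T$ respectively. Call $\gamma\in G(K)$ {\em good} if each scheme
$\gamma S_K\cap Y$ lies in $Y^\circ$ and has an isomorphism with $T_K$ under
which every $\sigma f$ is a square. If $G(k((\tau)))$ has a good point, then
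the good points of $G(k)$ are Zariski dense.
\end{lemma}

\begin{proof}
The schemes $\gamma S\cap Y$ form a proper family over $G$. Along $Y^\circ$ it
is cut out of $G\times S$ locally by $d$ equations. Where a fibre is \'etale,
$S$ is therefore smooth, and the family is \'etale by the Jacobian criterion.
So the $\gamma$ for which all the fibres are \'etale and lie in the $Y^\circ$
form an open set, over which the families are finite \'etale. The choices of
isomorphisms and of square roots form a finite \'etale scheme over this open
set. It is smooth over $k$ and has a $k((\tau))$-point. Hence its $k$-points
are dense in some component, and this component dominates $G$.
\end{proof}

We also use Kleiman's theorem~\cite{Kl} that a general translate of $S$ meets
a given subvariety in the expected dimension or not at all. This holds in any
characteristic.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
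In the symplectic case, put $\sigma_{d+1}=1$ and
$\sigma_j=-\alpha_j\sigma_{j-1}$. Then $-\sigma_{j-1}\sigma_j$ equals
$\alpha_j$ up to a square. For a path $\pi$ from any vertex to a leaf, set
$$
T_\pi\ :=\ S_{\nu(\pi)}\times
\prod_{j\in J(\pi)}\Spec k[\theta]/(\theta^2-\alpha_j).
$$
In the orthogonal case, put $\sigma_j=1$ and $T_\pi=S_{\nu(\pi)}$. Call $\gamma$
{\em good for a level} of the tree if each vertex $x$ of that level satisfies
the following.
\begin{enumerate}
\item[(a)] $\gamma S\cap\ov{O_x}$ lies in $O_x$ and is isomorphic to
$\coprod T_\pi$, taken over the paths from $x$ to a leaf.
\item[(b)] In the symplectic case, the isomorphism makes
$\sigma_{\rho_\pi(c)}f_{cc}$ a square on $T_\pi$ for each mark $c\leq m$.
\end{enumerate}
We show, from the leaves to the root, that good points are dense in $G(k)$.

At the leaves (b) is vacuous. Choose $\gamma$ so that $\gamma^{-1}\Phi^d$
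induces $F$. By~\eqref{eq:restrict}, $\gamma S\cap X_\nu\Phi^d\simeq S_\nu$.
Lemma~\ref{lem:large}, with $Y^\circ$ the Schubert cell, gives a dense set of
$\gamma$ with this property. For a general one, $\gamma S$ misses
$X_\nu\Phi^d\setminus O_{z(\nu,d)}$.

Now consider step $(p,q)$. Let $\gamma\in G(k)$ be general and good for the
level after it. Put
$$
K=k((\tau)),\qquad t=-\sigma_p\tau^{-2},\qquad u=u_{pq},\qquad f=f_{pq}.
$$
By Lemma~\ref{lem:large}, it is enough to show that $u(-t)\gamma\in G(K)$ is
good for the level before it. Let $x$ be a vertex of that level. Translation
identifies $u(-t)\gamma S_K\cap\ov{O_x}$ with
\begin{equation}\label{eq:fibre}
\gamma S_K\cap u(t)\ov{O_x},
\end{equation}
and it preserves $f_{cc}$ for $c<p$.

Suppose $(p,q)\notin D(x)$. Then \eqref{eq:fibre} is
$(\gamma S\cap\ov{O_x})_K$. Its translate by $u(-t)$ stays in $O_x$, since $t$
is transcendental over $k$. The only new instance of (b) has $c=p=q$, with
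label $p$. There the pivot becomes $f_{pp}+\sigma_p\tau^{-2}$, which is
$\sigma_p$ times a square.

Suppose $(p,q)\in D(x)$, and let $y$ and $\Gamma$ be as in Section 3. Let
$\widetilde\Gamma$ be the normalization of $\Gamma$, and form
$$
\mathcal Y\ :=\ \gamma S\times_X\widetilde\Gamma\times_{\mathbb P^1}
\Spec k[[\tau]],
$$
where the last factor maps to $\mathbb P^1$ by $t$. This scheme is proper over
$k[[\tau]]$. Its closed fibre is finite and lies over the schemes
$\gamma S\cap O_z$ for the children $z$. So $\mathcal Y$ is finite, and it is
the disjoint union of its local pieces at the closed points.

Over $O_z$, the variety $\widetilde\Gamma$ is locally $\widetilde W$, since
$1/f$ is regular there. Let $\xi$ be a point of the \'etale $k$-scheme
$\gamma S\times_X\widetilde O$, with residue field $k'$. Let $h$ be a local
equation of $\widetilde O$. The local ring of $\gamma S\times_X\widetilde W$ at
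$\xi$ has dimension at least 1, and $h$ generates its maximal ideal. Its
completion is therefore $k'[[h]]$, and the piece of $\mathcal Y$ at $\xi$ is
\begin{equation}\label{eq:piece}
\Spec\ k'[[h,\tau]]\big/\big(1/f+\tau^2/\sigma_p\big).
\end{equation}
Its generic fibre has $h\neq0$ and so lies over $O_y$, where $\Gamma$ is
already normal. Hence the generic fibre of $\mathcal Y$ is \eqref{eq:fibre}.

If $f$ has a simple pole, then \eqref{eq:piece} is $\Spec k'[[\tau]]$. Except
for the symplectic doubling moves, the child $z$ thus contributes exactly
$(\gamma S\cap O_z)_K$.

Consider a symplectic doubling move and a path from $z$ to a leaf. By
Lemmas~\ref{lem:arcs} and~\ref{lem:labels}, the marks $b$ and $q$ have labels
$j-1$ and $j$, where $j$ is the recorded label. For (M6), the cover
$\widetilde O\to O_z$ adjoins a square root of $-f_{bb}f_{qq}$. By (b), this
amounts to a square root of $-\sigma_{j-1}\sigma_j$, and so of $\alpha_j$. For
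(M5) we have $j=p$. By Lemma~\ref{lem:local}\,(3), condition (b), and Hensel's
lemma, we may rescale $h$ so that $f=\sigma_{p-1}h^{-2}$. Then
\eqref{eq:piece} reads $(h/\tau)^2=-\sigma_{p-1}/\sigma_p$, and again its
generic fibre adjoins a square root of $\alpha_j$. This proves the isomorphism
in (a).

The points $Z\in O_y$ with $u(-f(Z))Z\notin O_x$ form a set of codimension at
least $d$ in $X$. As $\gamma$ is general, $\gamma S$ meets this set in finitely
many points. At those points $f$ is algebraic over $k$, so it differs from
$t$. This completes (a).

For (b), let $c\leq m$ be a mark of $x$, so that $c<p$. If $c$ is not involved
in the move, then $f_{cc}$ is a unit on $W$. By Hensel's lemma it has the
square class of its value at $\xi$. Otherwise $c=a$, and we apply
Lemma~\ref{lem:local}\,(3). For (M2), $f_{aa}$ has the class of $f_{qq}(\xi)$.
For (M1), it has the class of $-f=-t$, which is that of $\sigma_p$. In each
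case this is the class prescribed by the label of the successor. The induction
is complete.

Finally, take a general $\gamma$ that is good for the root, and let $F^i$ be
the flag induced by $\gamma^{-1}\Phi^{c_i}$. By~\eqref{eq:restrict} and
Theorem~\ref{thm:rule}\,(1),
$$
S\cap\bigcap_iX_{\lambda^i}F^i\ \simeq\ \gamma S\cap O_{x_0}\ \simeq\
\coprod_\pi T_\pi.
$$
By~\eqref{eq:dim}, the intersection lies in the open cells.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:problems}]
Take $S=X(n)$. The only non-empty $S_\nu$ is a rational point, for
$\nu=(n,\ldots,2,1)$. Let $\mathcal F$ be the variety of $s$-tuples of flags and
$\mathcal Z\to\mathcal F$ the family of intersections. The total space
$\mathcal Z$ is integral, as it is a bundle over $X(n)$ whose fibre is a
product of Schubert varieties. Theorem~\ref{thm:scheme} gives one transverse
fibre, so the general fibre is transverse. This proves (1) and the count in
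(2).

For the rest of (2), apply the theorem over the large field
$K=k((\alpha_1))\cdots((\alpha_N))$. The Galois group of $K$ acts on the
resulting fibre through a subgroup of the monodromy group. The fibre is the
union of the spectra of $g$ multiquadratic fields of degree $2^e$, so this
subgroup has the stated form.

For (3), use subscripts $B$ and $C$ for the two cases. In characteristic 2,
the quotient of the orthogonal space by $\Span{e_0}$ is the symplectic space.
Each vector has a unique isotropic lift, given by
$x_0^2=\sum x_ix_{\ov\imath}$. Projection is thus a bijection on isotropic
subspaces which preserves dimensions of intersections. It gives bijective
morphisms $\mathcal F_B\to\mathcal F_C$ and $\mathcal Z_B\to\mathcal Z_C$, and
the square of any element of $k(\mathcal F_B)$ lies in $k(\mathcal F_C)$.

Intersection numbers do not depend on the characteristic, so $k(\mathcal Z_C)$
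has degree $2^eg$ over $k(\mathcal F_C)$. By (1), its maximal separable
subextension $L$ has degree $g$. The field $k(\mathcal Z_B)$ is separable over
$k(\mathcal F_B)$ and purely inseparable over $L$, so it is their compositum.
Hence every element of $k(\mathcal Z_C)$ has its square in $L$, and
$$
k(\mathcal Z_C)\ =\ L[\theta_1,\ldots,\theta_e]/
(\theta_1^2-a_1,\ldots,\theta_e^2-a_e)
$$
for some $a_i\in L$. This presentation holds over a dense open subset of
$\mathcal F_C$, and it gives the stated fibres.
\end{proof}

\noindent{\bf Remarks.}
\begin{enumerate}
\item
With all $\alpha_j=1$, Theorem~\ref{thm:scheme} makes every solution of a
Schubert problem rational over any large field. Other choices give other
counts. Over $\mathbb R$ or $\mathbb Q_p$, for any set $A$ of integers, there
are flags for which the problem on $C_n$ has exactly
$$
2^e\cdot\#\{\pi\mid \nu(\pi)=(n,\ldots,1),\ J(\pi)\subset A\}
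$$
rational solutions. Simply take $\alpha_j$ to be a square exactly when
$j\in A$.

\item
Largeness is necessary in Theorem~\ref{thm:scheme}\,(2). Suppose first that
$k$ is infinite and not large. The square of a suitable curve is then a
projective surface $S$ whose set $\Sigma$ of smooth rational points is finite
and non-empty. Embed $S$ in $\mathbb P^{n-1}$ by a sufficiently ample linear
system. By Bertini's theorem, a general hyperplane and quadric through
$\Sigma$ cut $S$ in an \'etale scheme. Embed $\mathbb P^{n-1}$ in $C_n$ by
sending a line of $\Span{e_1,\ldots,e_n}$ to its sum with its annihilator in
$\Span{e_{\ov1},\ldots,e_{\ov n}}$. Let $F_n$ be the graph of the quadric, let
$F_{n-1}$ be its part over the hyperplane, and choose the rest of $F$
generally. Then $S_{(2)}$ is that \'etale scheme. Since $Q_1^2=2Q_2$, the
theorem would give $S$ at least $2|\Sigma|$ smooth rational points, which is
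absurd.

If $k$ is finite, take $S=C_n$ and every $\lambda^i=(1)$. The number of
solutions is at least the number of standard shifted staircase tableaux. By
the hook formula this is at least $d!/(2n)^d$, which exceeds $\#C_n(k)$ for
large $n$.

\item
We have not decided whether every Schubert problem on $B_n$ or $C_n$ has a
transverse instance with all solutions defined over $\mathbb Q$. The surface
in the previous remark does not settle this.
\end{enumerate}

\end{document}
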